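\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem*{convention*}{Convention}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark} \newtheorem{remark}{Remark}
\theoremstyle{definition} \newtheorem{ex}{Example}
\newtheorem*{defn}{Definition}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbM}{\mathbb{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\dc}{\operatorname{dc}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}

\title{The Exact Determinantal Complexity of Power Sums}
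\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a complex form of degree $d\geq 2$. Its determinantal complexity $\dc(f)$ is the least size of a matrix of affine linear forms with determinant $f$. We prove that
\[
\dc(f)\geq \lceil c/2\rceil(d-1)+1
\]
whenever the singular locus of $f$ has codimension $c\geq 5$. This determines the determinantal complexity of all power sums: $\dc(x_1^d+\cdots+x_N^d)$ equals $d$ for $N\leq 4$, and $\lceil N/2\rceil(d-1)+1$ for $N\geq 5$. For $N\geq 5$ it also gives the least number of vertices of an unrestricted algebraic branching program for the power sum.

We further prove that a linear determinantal hypersurface in $\bbP^n$ with a smooth reduced component of degree $d$ has degree at least $\lfloor n/2\rfloor(d-1)+1$. This bound is attained for all $n,d\geq 2$.

Both bounds come from a vanishing theorem for a complex of differential forms on the Tjurina transform of the generic determinant.
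\end{abstract}
\maketitle

\section{Introduction}

Let $f\in\bbC[x_1,\dots,x_N]$. A \emph{determinantal representation} of $f$ is a square matrix $A$ of affine linear forms with $\det A=f$. Valiant~\cite{Va} showed that one always exists, and the least possible size is the \emph{determinantal complexity} $\dc(f)$. For a form $f$ we write $\Sing(f)\subset\bbC^N$ for the common zero set of its partial derivatives.

Few values of $\dc$ are known. A standard test case is the power sum
\[
p_{N,d}=x_1^d+\cdots+x_N^d .
\]
A binary form is a product of linear forms, so $p_{N,d}$ is a sum of $\lceil N/2\rceil$ such products. This gives a representation of size $\lceil N/2\rceil(d-1)+1$. The problem is whether cancellations in a general determinant can do better. See \cite[\S1.1.2]{Ju} for a recent account.

In this paper we show that they cannot, once there are five variables.

\begin{thm*}
Let $d\geq 2$. Then
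\[
\dc(x_1^d+\cdots+x_N^d)=
\begin{cases}
d & \text{if } N\leq 4,\\
\lceil N/2\rceil(d-1)+1 & \text{if } N\geq 5.
\end{cases}
\]
\end{thm*}

The lower bound holds for every form of degree $d$ whose singular locus has codimension $c\geq 5$, with $c$ in place of $N$ (Theorem~\ref{thm; affine}). We also find the least degree of a linear determinantal hypersurface in $\bbP^n$ that has a smooth reduced component of degree $d$ (Theorem~\ref{thm; component} and Corollary~\ref{cor; sharp}).

Mignon and Ressayre~\cite{MR} computed $\dc$ for quadratic forms. Alper, Bogart and Velasco~\cite{ABV} proved $\dc(f)\geq c+1$ for $d\geq 3$ and $c\geq 5$, which settles $p_{N,3}$ for even $N$. Kumar and Volk~\cite{KV1} proved $\dc(p_{N,N})\geq 3N/2-3$. The first superlinear bound is due to Sheshadri~\cite{Sh1,Sh2}, who used polar degrees to show
\[
\dc(p_{N,d})\geq \frac{(N-1)(d-1)}{4\mathrm{e}} .
\]
Another proof of a quadratic bound for $d=N$ is in~\cite{KV2}. It is also shown in~\cite{Sh2} that the polar method cannot give more than $(1+o(1))N^2/(4\mathrm{e})$ for $p_{N,N}$, whereas by the theorem above the true value is asymptotic to $N^2/2$. Sheshadri's bound holds for limits of determinants as well. Ours does not (\S\ref{S; border}).

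Two further results are close to ours. In~\cite[Theorem 4.1]{Sh3} Sheshadri proves that a representation whose cokernel is free of rank one on the hypersurface has size at least $2d-1$. Together with the Grothendieck--Lefschetz theorem, this gives the cases $N=5,6$ above. Kumar~\cite{Ku} used the singular locus to prove a bound of the same shape as ours for \emph{homogeneous} algebraic branching programs, a restricted class of representations. Chatterjee, Kumar, She and Volk~\cite{CKSV} obtained a quadratic bound for layered programs. Corollary~\ref{cor; abp} gives the exact number of vertices with neither restriction.

In \S\ref{S; forms} we attach a complex of differential forms to a morphism, and describe its dual. In \S\ref{S; tjurina} we compute this complex for the Tjurina transform of the generic determinant. After restriction to a linear space of matrices and a suitable twist, all of its cohomology comes from one Chern class (Proposition~\ref{prop; vanishing}). This needs no transversality assumption on the linear space.

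The lower bounds are proved in \S\ref{S; main}. If the matrix is too small, the hypersurface carries a twisted differential form, and this form defines a nonzero functional on the cohomology just computed. For a smooth projective hypersurface this is impossible for degree reasons. For the cone defined by $f$ we show that the Chern class is supported at infinity, and that the functional vanishes on it. In \S\ref{S; powersums} we give the matching constructions, and \S\ref{S; examples} contains examples.

\section{Complexes of Relative Differential Forms}
\label{S; forms}

\begin{convention*}
Varieties are irreducible, reduced and defined over $\bbC$. We write $\Omega^j_Z$ for the sheaf of K\"ahler $j$-forms, and $\Omega_Z=\Omega^1_Z$. The symbol $H^i$ denotes hypercohomology when applied to a complex, and $H^i_B$ denotes cohomology with supports in $B$.
\end{convention*}

Fix an integer $k\geq 0$.

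\begin{defn}
Let $\varphi\colon Z\to M$ be a morphism of varieties with $M$ smooth. We define $\calA^k(\varphi)$ to be the complex
\[
\varphi^*S^k\Omega_M\longrightarrow \varphi^*S^{k-1}\Omega_M\otimes\Omega^1_Z\longrightarrow\cdots\longrightarrow\Omega^k_Z
\]
on $Z$, in degrees $0,\dots,k$. To describe its differential, choose local coordinates $y_i$ on $M$, and write sections of $S^\bullet\Omega_M$ as polynomials in $Y_i=dy_i$. The differential is the $\calO_Z$-linear map
\[
Q\otimes\zeta\longmapsto\sum_i \frac{\partial Q}{\partial Y_i}\otimes \varphi^*dy_i\wedge\zeta .
\]
\end{defn}

Thus $\calA^k(\varphi)$ is the $k$th symmetric power of the complex $[\varphi^*\Omega_M\to\Omega_Z]$, placed in degrees $0$ and $1$. In characteristic zero a symmetric power is a direct summand of a tensor power. Hence it preserves quasi-isomorphisms between bounded complexes of vector bundles.

We will use three properties of these complexes.

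\begin{enumerate}
\item[(A1)] Consider a commutative square with $M$ and $M'$ smooth:
\[
\begin{tikzcd}
Z' \arrow{r}{\psi} \arrow[swap]{d}{\varphi'} & Z \arrow{d}{\varphi}\\
M' \arrow{r}{s} & M .
\end{tikzcd}
\]
Pullback of forms gives a chain map $\calA^k(\varphi)\to\psi_*\calA^k(\varphi')$. By adjunction we obtain a morphism
\[
Ls^*R\varphi_*\calA^k(\varphi)\longrightarrow R\varphi'_*\calA^k(\varphi') .
\]
The square need not be cartesian.
\item[(A2)] The last term is a subcomplex $\Omega^k_Z[-k]\subset\calA^k(\varphi)$. So a class in $H^k(Z,\Omega_Z^k)$ defines a class in $H^{2k}(Z,\calA^k(\varphi))$, which we denote by the same symbol.
\item[(A3)] Let $i\colon X\to M$ be the inclusion of a prime divisor, with local equation $f$ and normal bundle $\calN=\calO_X(X)$. The section $(df)^k$ of $i^*S^k\Omega_M$ defines a chain map
\[
\iota\colon\calN^{-k}\longrightarrow\calA^k(i).
\]
It is a quasi-isomorphism on the smooth locus of $X$, because there $\calN^{-1}\to[i^*\Omega_M\to\Omega_X]$ is one.
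\end{enumerate}

Now let $Z$ be smooth of dimension $e\geq k$, and put
\[
\calB^k(\varphi)=\mathcal{H}om(\calA^k(\varphi),\Omega^e_Z).
\]
The wedge product identifies its term of degree $-j$ with $(\varphi^*S^{k-j}\Omega_M)^\vee\otimes\Omega_Z^{e-j}$. We write $\langle\ ,\ \rangle\colon\calB^k(\varphi)\otimes\calA^k(\varphi)\to\Omega^e_Z$ for the evaluation pairing. The dual of the inclusion in (A2) is a quotient map
\begin{equation}\label{eq; quotient}
\calB^k(\varphi)\longrightarrow\Omega_Z^{e-k}[k].
\end{equation}
Pairing with the subcomplex $\Omega^k_Z[-k]$ factors through this quotient.

The dual complex can also be pulled back, as long as the dimension does not change.

\begin{lemma}\label{lemma; pullback}
Let $\pi\colon Z\to X$ be a morphism of smooth varieties of the same dimension $e\geq k$, and let $\varphi\colon X\to M$ be a morphism to a smooth variety. Then pullback of forms defines a chain map $\pi^*\calB^k(\varphi)\to\calB^k(\varphi\pi)$, and
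\[
\langle\pi^*b,\pi^*a\rangle=\pi^*\langle b,a\rangle
\]
for local sections $b$ of $\calB^k(\varphi)$ and $a$ of $\calA^k(\varphi)$.
\end{lemma}

\begin{proof}
Up to a sign depending only on $j$ and $e$, the differential of $\calB^k(\varphi)$ in degree $-j$ is
\[
R\otimes\zeta\longmapsto\sum_i\Bigl(R\circ\frac{\partial}{\partial Y_i}\Bigr)\otimes\varphi^*dy_i\wedge\zeta .
\]
The same formula holds on $Z$, with $\varphi\pi$ in place of $\varphi$. Both assertions follow because $\pi^*$ respects wedge products.
\end{proof}

\begin{remark}
For smooth $Z$, the complex $\calA^k(\varphi)[k]$ is the $k$th derived exterior power of the relative cotangent complex~\cite{Il}. The complexes $\calB^k(\varphi)$ occur in Laumon's formula for the graded direct image of a filtered $D$-module~\cite{La}. Our use of (A1) is a derived counterpart of the restriction theorem for Hodge ideals of Musta\c{t}\u{a} and Popa~\cite{MP}. The Hodge ideals of the determinant were computed by Perlman and Raicu~\cite{PR}. The proofs below do not rely on these results.
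\end{remark}

\section{The Universal Matrix and a Vanishing Theorem}
\label{S; tjurina}

\subsection{The Tjurina Transform}
Let $P=\bbP^n$ and $m\geq 2$. Let $\bbM$ be the total space of the vector bundle $\mathcal{H}om(\calO_P^m,\calO_P(1)^m)$. An $m\times m$ matrix $A$ of linear forms on $P$ is the same as a section
\[
s\colon P\to\bbM .
\]
Let $D\subset\bbM$ be the divisor of singular matrices. Its \emph{Tjurina transform} is
\[
Y=\{(a,[v])\in\bbM\times\bbP^{m-1}\mid av=0\},
\]
with projection $\nu\colon Y\to\bbM$. The construction goes back to~\cite{Tj}. See \cite[\S3.2]{Zh} for its description as a bundle over the space of kernels.

Write $\calO(i,j)$ for the pullback of $\calO_P(i)\boxtimes\calO_{\bbP^{m-1}}(j)$ to $\bbM\times\bbP^{m-1}$. For fixed $v\neq 0$ the map $a\mapsto av$ is linear and surjective. Hence $Y$ is a vector bundle over $P\times\bbP^{m-1}$, and it is the zero scheme of a transversal section of $\calO(1,1)^m$. In particular $Y$ is smooth, with conormal bundle $\calO(-1,-1)^m|_Y$. Over the open set of matrices of rank at least $m-1$, the divisor $D$ is smooth and $\nu$ is an isomorphism onto it.

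\subsection{The Vanishing Theorem}
Given $A$, with section $s$, we put
\[
\calF=Ls^*R\nu_*\calA^k(\nu).
\]
Let $\xi\in H^1(\bbP^{m-1},\Omega^1)$ be the first Chern class of $\calO(1)$. We use the same letter for its pullbacks. By (A2), the class $\xi^k$ defines a morphism $\calO_{\bbM}[-2k]\to R\nu_*\calA^k(\nu)$, and hence a morphism
\[
\gamma\colon\calO_P[-2k]\longrightarrow\calF .
\]

\begin{prop}\label{prop; vanishing}
Assume that $n\geq 2k+1$, and let $t=m+k-n$. For every matrix $A$ we have $H^i(P,\calF(t))=0$ for $i\neq 2k$, and
\[
\gamma\colon H^0(P,\calO(t))\longrightarrow H^{2k}(P,\calF(t))
\]
is surjective.
\end{prop}

\begin{proof}
We push forward a Koszul resolution, as in the method of Kempf, Lascoux and Weyman~\cite{We}. Let $W^j$ be the pullback of $\Omega^j_{\bbP^{m-1}}$ to $\bbM\times\bbP^{m-1}$. The conormal sequence
\[
0\to\calO(-1,-1)^m|_Y\to\nu^*\Omega_{\bbM}\oplus W^1|_Y\to\Omega_Y\to 0
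\]
gives a quasi-isomorphism
\[
[\calO(-1,-1)^m|_Y\to W^1|_Y]\longrightarrow[\nu^*\Omega_{\bbM}\to\Omega_Y]
\]
which is pullback of forms in degree $1$. Taking $k$th symmetric powers, we may replace $\calA^k(\nu)$ by a complex whose term of degree $j$ is
\[
S^{k-j}\bbC^m\otimes W^j\otimes\calO(j-k,j-k)|_Y,\qquad 0\leq j\leq k .
\]
The sheaf $\calO_Y$ has a Koszul resolution with terms $\bigwedge^b\bbC^m\otimes\calO(-b,-b)$, for $0\leq b\leq m$.

Consider the natural morphism $W^k[-k]\to\calA^k(\nu)$ on $\bbM\times\bbP^{m-1}$. It accounts for the term with $(j,b)=(k,0)$. Its cone $C$ is therefore an iterated extension of shifts of the bundles
\[
W^j\otimes\calO(-w,-w),\qquad w=k-j+b,\quad (j,b)\neq(k,0).
\]
For all of them $1\leq w\leq m+k$. Pushing such a bundle forward to $\bbM$ and applying $Ls^*$ gives
\[
\calO_P(-w)\otimes R\Gamma(\bbP^{m-1},\Omega^j(-w)).
\]
Bott's formula~\cite[Ch.~I, \S1.1]{OSS} says that for $w>0$ the sheaf $\Omega^j_{\bbP^{m-1}}(-w)$ has no cohomology unless $w\geq m-j$. Since $j\leq k$, only the values
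\[
m-k\leq w\leq m+k
\]
contribute. For these values
\[
-n\leq t-w\leq 2k-n\leq -1,
\]
so $\calO_P(t-w)$ has no cohomology. Thus $C$ contributes nothing to $H^\bullet(P,\calF(t))$.

It remains to consider $W^k[-k]$. The only cohomology of $\Omega^k_{\bbP^{m-1}}$ is $H^k$, which is spanned by $\xi^k$ (and is zero if $k\geq m$). Hence $\gamma$ maps $H^{i-2k}(P,\calO(t))$ onto $H^i(P,\calF(t))$ for all $i$. Since $t\geq -n$, the first group vanishes for $i\neq 2k$.
\end{proof}

\section{The Main Bounds}
\label{S; main}

\subsection{Statements}

\begin{thm}[Main Bound I]\label{thm; component}
Let $n,d\geq 2$, and let $X=V(f)\subset\bbP^n$ be a smooth hypersurface of degree $d$. Let $A$ be an $m\times m$ matrix of linear forms with $\det A=fg$, where $f$ does not divide $g$. Then
\[
m\geq\lfloor n/2\rfloor(d-1)+1 .
\]
\end{thm}

\begin{thm}[Main Bound II]\label{thm; affine}
Let $f$ be a form of degree $d\geq 2$ such that $\Sing(f)$ has codimension $c\geq 5$. Then
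\[
\dc(f)\geq\lceil c/2\rceil(d-1)+1 .
\]
\end{thm}

We prove the two theorems together. First we put the second one in projective form. Let $k=\lceil c/2\rceil-1$ and $n=2k+1$, so that $5\leq n\leq c$. Restrict $f$ to a general linear subspace of dimension $n$. This does not increase $\dc(f)$. The subspace meets $\Sing(f)$ only at the origin, so by Bertini's theorem the restricted form $f(x_1,\dots,x_n)$ defines a smooth hypersurface in $\bbP^{n-1}$. Homogenizing a representation of size $m$ with a new variable $x_0$ gives a matrix of linear forms with determinant $x_0^{m-d}f$.

In both theorems we now have an $m\times m$ matrix $A$ of linear forms on $P=\bbP^n$ with $\det A=fg$. The hypersurface $X=V(f)\subset P$ is irreducible of dimension $e=n-1$, and $g$ does not vanish identically on it. The two cases are as follows.

\begin{enumerate}
\item[(I)] $X$ is smooth and $k=\lfloor n/2\rfloor-1$, so that $e>2k$. We put $\Sigma=X$.
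\item[(II)] $X$ is the cone with vertex $[1:0:\cdots:0]$ over a smooth hypersurface $\Sigma$ of the hyperplane $x_0=0$. Here $g=x_0^{m-d}$, $e=2k$ and $k\geq 2$.
\end{enumerate}

In either case $n\geq 2k+1$, and we have to prove that $m>(k+1)(d-1)$. For the rest of this section we assume, for a contradiction, that
\begin{equation}\label{eq; small}
m\leq(k+1)(d-1).
\end{equation}

\subsection{The Kernel Map}
Let $X^\circ$ be the smooth locus of $X$. It contains $\Sigma$. Let $U=X\cap\{g\neq 0\}$ in case (I), and let $U=X\smallsetminus\Sigma$ be the affine cone in case (II). Then $X=X^\circ\cup U$, and $g$ has no zero on $U$.

\begin{lemma}\label{lemma; kernel}
There are a projective birational morphism $\pi\colon Z\to X$ and a morphism $v\colon Z\to\bbP^{m-1}$ with the following properties.
\begin{enumerate}
\item $A(\pi(z))\,v(z)=0$ for all $z\in Z$.
\item $\pi$ is an isomorphism over $U$, and $Z^\circ=\pi^{-1}(X^\circ)$ is smooth.
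\item In case (II), the irreducible components $B_l$ of $\pi^{-1}(\Sigma)$ are smooth divisors, and $v^*\calO(1)\cong\calO_Z(\sum_l b_lB_l)$ for some integers $b_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that $A$ has rank $m-1$ at every point of $U$. Where the rank is at most $m-2$, the differential of $\det A$ vanishes. Such a point of $U$ is singular on $X$, which proves the claim in case (I). In case (II) we use an argument of von zur Gathen~\cite{vzG}. The locus in $\{x_0\neq 0\}\cong\bbC^n$ where the rank is at most $m-2$ is contained in the vertex. If it is nonempty, its codimension is at most $4$. Since $n\geq 5$, it is empty.

So the kernel of $A$ defines a morphism $U\to\bbP^{m-1}$. By Hironaka's theorem its indeterminacy on $X$ can be removed by blowing up smooth centers lying over $X\smallsetminus U\subset X^\circ$. In case (II) we may also arrange that $\pi^{-1}(\Sigma)$ has simple normal crossings. This gives (1), (2) and the first part of (3).

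In case (II), $\Sigma$ is a smooth hypersurface of dimension at least $3$. By the Grothendieck--Lefschetz theorem its Picard group is generated by the hyperplane class. Hence the normal affine cone $U$ has trivial class group~\cite[Exercise II.6.3]{Ha}. So $v^*\calO(1)$ is trivial on $U$, and a trivialization is a rational section whose divisor is supported on $\pi^{-1}(\Sigma)$.
\end{proof}

Let $i\colon X\to P$ be the inclusion, and put $q=i\pi$ and $B=\pi^{-1}(\Sigma)$. By (1) we have a commutative square
\[
\begin{tikzcd}
Z \arrow{r}{{(sq,\,v)}} \arrow[swap]{d}{q} & Y \arrow{d}{\nu}\\
P \arrow{r}{s} & \bbM .
\end{tikzcd}
\]
By (A1) it gives a morphism
\[
\beta\colon\calF\longrightarrow Rq_*\calA^k(q).
\]
The composite $\beta\gamma$ is the class $\xi^k\in H^{2k}(Z,\calA^k(q))$, where now $\xi=c_1(v^*\calO(1))$.

\begin{lemma}\label{lemma; generic}
The morphism $\beta$ is an isomorphism in a neighborhood in $P$ of any point $x\in X^\circ\cap U$.
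\end{lemma}

\begin{proof}
Near $s(x)$ the map $\nu$ is the inclusion of the smooth divisor $D$. By (A3), $R\nu_*\calA^k(\nu)$ is there the free $\calO_D$-module generated by $(d\det)^k$. The pullback of $\det$ by $s$ is $fg$, which is a local equation of $X$ at $x$. So near $x$ the complex $\calF$ is a free $\calO_X$-module of rank one in degree $0$.

Near $x$ the map $q$ is the inclusion of the smooth divisor $X$. So $Rq_*\calA^k(q)$ is the free $\calO_X$-module generated by $(df)^k$. The map $\beta$ sends the first generator to $(d(fg))^k=g^k(df)^k$, and $g(x)\neq 0$.
\end{proof}

\subsection{A Nonzero Functional}
Let $t=m+k-n$, and let $\calN=\calO_X(d)$ be the normal bundle of $X$. The dualizing sheaf of $X$ is $\omega_X=\calO_X(d-n-1)$, so
\[
\omega_X\otimes\calN^k(-t)\cong\calO_X\bigl((k+1)(d-1)-m\bigr).
\]
By \eqref{eq; small} this line bundle has a nonzero section $\alpha$.

Dualizing (A3) on $X^\circ$, we regard $\alpha$ as an element of $H^0(X^\circ,\calB^k(i)(-t))$. By Lemma~\ref{lemma; pullback} it has a pullback
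\[
\pi^*\alpha\in H^0(Z^\circ,\calB^k(q)(-t)).
\]
In case (II) this class is not defined at the vertex, so we pair it with classes supported on $B\subset Z^\circ$. This loses nothing, because the map
\begin{equation}\label{eq; supports}
H^e_B(Z,\calA^k(q)(t))\longrightarrow H^e(Z,\calA^k(q)(t))
\end{equation}
is bijective. Indeed, in case (I) we have $B=Z$. In case (II) the complement $Z\smallsetminus B\cong U$ is affine, so the complex has no cohomology on it in degrees above $k$, and $e-1=2k-1>k$.

Let $\omega_Z$ be the dualizing sheaf of $Z$. It restricts to $\Omega^e_Z$ on $Z^\circ$. Using \eqref{eq; supports} and excision, we define $\lambda$ to be the composite
\[
H^e(Z,\calA^k(q)(t))\cong H^e_B(Z^\circ,\calA^k(q)(t))
\xrightarrow{\ \langle\pi^*\alpha,\,\cdot\,\rangle\ }H^e_B(Z^\circ,\Omega^e_Z)\longrightarrow H^e(Z,\omega_Z).
\]

\begin{prop}\label{prop; nonzero}
The composite $\lambda\beta\colon H^e(P,\calF(t))\to H^e(Z,\omega_Z)$ is not zero.
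\end{prop}

\begin{proof}
Choose $x\in X^\circ\cap U$ with $\alpha(x)\neq 0$. By Serre duality, the top cohomology of the dualizing sheaf of a projective variety is one-dimensional, and the local cohomology at any smooth point maps onto it. There is a map $\pi^*\omega_X\to\omega_Z$, given by pullback of forms on $Z^\circ$ and by the identity over $U$. It is an isomorphism near $x$. Hence
\[
\pi^*\colon H^e(X,\omega_X)\longrightarrow H^e(Z,\omega_Z)
\]
is an isomorphism.

Multiplication by $\alpha$ is an isomorphism $\calN^{-k}(t)\to\omega_X$ near $x$. So there is a class $a_x\in H^e_x(X,\calN^{-k}(t))$ whose image $a\in H^e(X,\calN^{-k}(t))$ satisfies $\alpha a\neq 0$. Consider
\[
a'=\pi^*\iota(a)\in H^e(Z,\calA^k(q)(t)).
\]

On the one hand, $a'$ comes from $H^e_x(P,Rq_*\calA^k(q)(t))$, because $a$ comes from $a_x$. By Lemma~\ref{lemma; generic}, $\beta$ identifies this group with $H^e_x(P,\calF(t))$. So $a'$ lies in the image of $\beta$.

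On the other hand, $X\smallsetminus\Sigma$ is affine or empty, and $e\geq 1$. So $a$ also comes from a class $a_\Sigma\in H^e_\Sigma(X,\calN^{-k}(t))$. Then $\pi^*\iota(a_\Sigma)$ is the preimage of $a'$ under \eqref{eq; supports}. Lemma~\ref{lemma; pullback} gives
\[
\langle\pi^*\alpha,\pi^*\iota(a_\Sigma)\rangle=\pi^*\langle\alpha,\iota(a_\Sigma)\rangle=\pi^*(\alpha a_\Sigma).
\]
Forgetting supports, we obtain $\lambda(a')=\pi^*(\alpha a)\neq 0$.
\end{proof}

\subsection{Proof of the Main Bounds}

\begin{proof}[Proof of Theorem~\ref{thm; component}]
In case (I) we have $e>2k$. So $H^e(P,\calF(t))=0$ by Proposition~\ref{prop; vanishing}. This contradicts Proposition~\ref{prop; nonzero}.
\end{proof}

In case (II) we have $e=2k$, and one more step is needed. Restriction to $X^\circ$, followed by \eqref{eq; quotient}, gives a map
\[
\rho\colon H^0(X,\omega_X\otimes\calN^k)\longrightarrow H^0(X^\circ,\calB^k(i))\longrightarrow H^k(X^\circ,\Omega^k_X).
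\]
It is a form of Griffiths' residue map.

\begin{lemma}\label{lemma; weight}
In case (II), every class in the image of $\rho$ restricts to zero in $H^k(\Sigma,\Omega^k_\Sigma)$.
\end{lemma}

\begin{proof}
Let $\bbC^*$ act on $P$ by scaling $x_1,\dots,x_n$. This action preserves $X$ and $X^\circ$, so it acts naturally on $\omega_X$, on $\calN$ and on $\calB^k(i)$. The map $\rho$ and the restriction to $\Sigma$ are equivariant. The action fixes $\Sigma$ pointwise, so it is trivial on $H^k(\Sigma,\Omega_\Sigma^k)$. It suffices to show that the weight $0$ does not occur in the source of $\rho$.

By adjunction, $\omega_X\otimes\calN^k=\omega_P((k+1)X)|_X$. Line bundles on $P$ have no $H^1$, so every section lifts to a section of $\omega_P((k+1)X)$. In the chart $x_0=1$, the sections of the latter are spanned by the forms
\[
\frac{h(x_1,\dots,x_n)\,dx_1\wedge\cdots\wedge dx_n}{f^{k+1}},
\]
with $h$ homogeneous of degree at most $(k+1)d-n-1$. Such a form has weight $\deg h+n-(k+1)d\leq -1$.
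\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm; affine}]
We are in case (II). By Proposition~\ref{prop; vanishing}, every element of $\beta(H^e(P,\calF(t)))$ has the form $p\,\xi^k$ with $p\in H^0(P,\calO(t))$. We show that $\lambda(p\,\xi^k)=0$.

Let $\cl(B_l)\in H^1_{B_l}(Z,\Omega^1_Z)$ be the class of the smooth divisor $B_l$. It is represented locally by $dz/z$, where $z$ is an equation of $B_l$. Its image in $H^1(Z,\Omega_Z^1)$ is $c_1(\calO_Z(B_l))$. By Lemma~\ref{lemma; kernel}(3), the class
\[
\sum_l b_l\,\cl(B_l)\cup\xi^{k-1}\in H^k_B(Z,\Omega_Z^k)
\]
is a lift of $\xi^k$. Since \eqref{eq; supports} is bijective, we may use this lift to compute $\lambda$. It lies in the subcomplex $\Omega^k_Z[-k]$, so the pairing factors through \eqref{eq; quotient}. Put $\eta=\rho(p\alpha)$. Up to sign, $\lambda(p\,\xi^k)$ is then the image in $H^e(Z,\omega_Z)$ of
\[
\sum_l b_l\,\cl(B_l)\cup\pi^*\eta\cup\xi^{k-1}\in H^e_B(Z^\circ,\Omega^e_Z).
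\]

On $Z^\circ$, cup product with $\cl(B_l)$ is induced by the sheaf map
\[
\Omega^k_Z\longrightarrow\mathcal{H}^1_{B_l}(\Omega_Z^{k+1}),\qquad \zeta\longmapsto\frac{dz}{z}\wedge\zeta .
\]
This map kills the multiples of $z$ and of $dz$, so it factors through $\Omega^k_{B_l}$. Thus $\cl(B_l)\cup\pi^*\eta$ depends only on the restriction of $\pi^*\eta$ to $H^k(B_l,\Omega^k_{B_l})$. The morphism $B_l\to X^\circ$ factors through $\Sigma$, so this restriction is zero by Lemma~\ref{lemma; weight}.

Hence $\lambda\beta=0$, which contradicts Proposition~\ref{prop; nonzero}.
\end{proof}

\section{Power Sums and Branching Programs}
\label{S; powersums}

The upper bounds come from the usual matrix for a sum of products, with its diagonal entries left free.

\begin{lemma}\label{lemma; construction}
Let $r\geq 1$ and $d\geq 2$. Let $z_j$ and $\ell_{ij}$ be affine linear forms, for $1\leq i\leq r$ and $1\leq j\leq d$. Then there is a matrix of size $r(d-1)+1$, with entries among $0$, $z_j$ and $\pm\ell_{ij}$, whose determinant is
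\[
(z_1\cdots z_{d-1})^{r-1}\Bigl(z_1\cdots z_d+\sum_{i=1}^r\ell_{i1}\cdots\ell_{id}\Bigr).
\]
\end{lemma}

\begin{proof}
We may treat the $z_j$ and $\ell_{ij}$ as indeterminates. Let $H_i$ be the upper bidiagonal matrix with diagonal $z_1,\dots,z_{d-1}$ and superdiagonal $-\ell_{i2},\dots,-\ell_{i,d-1}$. The upper right entry of $H_i^{-1}$ is $\ell_{i2}\cdots\ell_{i,d-1}/(z_1\cdots z_{d-1})$. Let $H$ be block diagonal with blocks $H_1,\dots,H_r$. Let $a$ be the row with $\ell_{i1}$ in the first position of block $i$, and $b$ the column with $\ell_{id}$ in the last position of block $i$, with all other entries zero. Then
\[
\det\begin{pmatrix}z_d&a\\-b&H\end{pmatrix}=\det H\cdot(z_d+aH^{-1}b),
\]
which is the stated polynomial.
\end{proof}

We can now prove the theorem of the introduction.

\begin{cor}\label{cor; powersum}
Let $d\geq 2$. Then $\dc(p_{N,d})=d$ for $N\leq 4$, and $\dc(p_{N,d})=\lceil N/2\rceil(d-1)+1$ for $N\geq 5$.
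\end{cor}

\begin{proof}
Grouping the variables in pairs, write $p_{N,d}$ as a sum of $\lceil N/2\rceil$ products of $d$ linear forms. If $N\leq 4$ there are at most two products. Lemma~\ref{lemma; construction} with $r=1$ then gives a matrix of size $d$, and no smaller matrix has a determinant of degree $d$.

Let $N\geq 5$. For the upper bound, apply the lemma with $r=\lceil N/2\rceil$, $z_1=\cdots=z_{d-1}=1$ and $z_d=0$. The lower bound is Theorem~\ref{thm; affine}, since $\Sing(p_{N,d})=\{0\}$.
\end{proof}

\begin{cor}\label{cor; sharp}
For all $n,d\geq 2$, the Fermat hypersurface of degree $d$ in $\bbP^n$ attains the bound in Theorem~\ref{thm; component}.
\end{cor}

\begin{proof}
Let $r=\lfloor n/2\rfloor$. Then $p_{n+1,d}$ is a sum of $r+1$ products of linear forms. Take one of them as $z_1\cdots z_d$ in Lemma~\ref{lemma; construction}. The factor $g=(z_1\cdots z_{d-1})^{r-1}$ is not divisible by the irreducible form $p_{n+1,d}$.
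\end{proof}

An \emph{algebraic branching program} is an acyclic directed graph with a source and a sink, whose edges are labelled by affine linear forms. It computes the sum, over all paths from the source to the sink, of the products of the labels. We do not assume that it is layered or homogeneous.

\begin{cor}\label{cor; abp}
For $N\geq 5$ and $d\geq 2$, the least number of vertices of an algebraic branching program computing $p_{N,d}$ is $\lceil N/2\rceil(d-1)+2$.
\end{cor}

\begin{proof}
Consider a program with $m+1$ vertices. Let $T$ be the matrix of labels between the inner vertices. Let the row $a$ and the column $b$ list the labels from the source to the inner vertices and from these to the sink. Let $\ell$ be the label from the source to the sink. Since $T$ is nilpotent, the program computes
\[
\ell+a(I-T)^{-1}b=\det\begin{pmatrix}\ell&a\\-b&I-T\end{pmatrix},
\]
a determinant of size $m$. So Corollary~\ref{cor; powersum} gives the lower bound. It is attained by $\lceil N/2\rceil$ paths of length $d$ that share only their endpoints.
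\end{proof}

\section{Examples and Further Remarks}
\label{S; examples}

\subsection{Some Values}
The table compares $\dc(p_{N,N})$ with earlier lower bounds, rounded up.

\begin{center}
\begin{tabular}{c|cccc}
$N$ & $10$ & $20$ & $50$ & $100$\\
\hline
$3N/2-3$ \cite{KV1} & 12 & 27 & 72 & 147\\
$2N-1$ \cite{Sh3} & 19 & 39 & 99 & 199\\
$(N-1)^2/(4\mathrm{e})$ \cite{Sh1} & 8 & 34 & 221 & 902\\
\hline
$\dc(p_{N,N})$ & 46 & 191 & 1226 & 4951
\end{tabular}
\end{center}

\begin{ex}
Let $F_{r,d}=\sum_{i=1}^r x_{i1}\cdots x_{id}$, with $r\geq 3$ and $d\geq 2$. A linear substitution turns $F_{r,d}$ into $p_{2r,d}$. So Corollary~\ref{cor; powersum} and Lemma~\ref{lemma; construction} give $\dc(F_{r,d})=r(d-1)+1$. This equality is proved for $d\leq 4$ in~\cite[Theorem 1.5]{Ju}, and the general case is \cite[Question 1.7]{Ju}.
\end{ex}

\begin{ex}
The hypothesis $c\geq 5$ in Theorem~\ref{thm; affine} cannot be weakened. The form $p_{3,d}$ has $c=3$ and the form $p_{4,d}$ has $c=4$, and both have determinantal complexity $d<2d-1$. Their representations of size $d$ vanish at the origin, so the proof of Lemma~\ref{lemma; kernel} does not apply.
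\end{ex}

\subsection{Limits of Determinants}\label{S; border}
The \emph{border determinantal complexity} of $f$ is the least $m$ such that $f$ is a limit of determinants of affine linear $m\times m$ matrices. Theorem~\ref{thm; affine} does not hold for this measure.

Let $N\geq 5$ be odd, and let $f$ be a cubic form in $N$ variables defining a smooth hypersurface. Choose a nonzero point $y$ with $f(y)=0$, and a skew-symmetric $N\times N$ matrix $J$ with kernel $\bbC y$. The entries of the row $x^TJ$ span the linear forms vanishing at $y$. So $f=x^TJ\,T(x)\,x$ for some matrix $T(x)$ of linear forms. Since $x^TJx=0$, we have
\[
\det\begin{pmatrix}0&-x^TJ\\x&I-T(x)\end{pmatrix}=\det(I-T)\cdot x^TJ(I-T)^{-1}x=f+(\text{terms of degree}\geq 4).
\]
Replace $x$ by $\varepsilon x$, divide the first row by $\varepsilon^3$, and let $\varepsilon\to 0$. This shows that $f$ has border determinantal complexity at most $N+1$. By Theorem~\ref{thm; affine}, $\dc(f)\geq N+2$.

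We do not know the border determinantal complexity of $p_{N,d}$ in general.

\subsection{A Conjecture}
Our proofs use characteristic zero to resolve the kernel map and to take symmetric powers of complexes. We expect that the bounds do not depend on it.

\begin{conj}
Theorem~\ref{thm; component} holds over every algebraically closed field. Corollary~\ref{cor; powersum} holds over every algebraically closed field whose characteristic does not divide $d$.
\end{conj}

\end{document}
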